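# Holonomic Hecke eigensheaves with arbitrary wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected complex group. We prove that every semisimple $\check G$-connection on a smooth affine curve is the eigenvalue of a non-zero holonomic Hecke eigensheaf. There is no restriction on the genus, the slopes or the formal types, and the level is bounded by the slopes. We also show that every semisimple connection has a generic oper structure.

## 1. Introduction

Let $X$ be a smooth connected projective complex curve of genus $g$. Let $S\subset X$ be finite and non-empty, and put $U=X\setminus S$. Fix a divisor
$$D=\sum_{x\in S}n_x\,x,\qquad n_x\ge1,\qquad 2g-2+\deg D>0 .$$
Let $G$ be simple and simply connected, with Borel subgroup $B$, unipotent radical $N\subset B$, and dual group $\check G$. Let $\mathrm{Bun}_D$ be the stack of $G$-bundles on $X$ trivialized over $D$. The groups $G_D=G(\mathcal O_D)\supset N_D=N(\mathcal O_D)$ act on it. A non-degenerate character $\psi$ of $\mathfrak n_D=\operatorname{Lie}N_D$ is fixed in §2.

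The Galois-to-automorphic problem of the ramified geometric Langlands program [F2] asks for Hecke eigensheaves on $\mathrm{Bun}_D$ with a prescribed $\check G$-connection on $U$ as eigenvalue.

**Theorem A.** *Let $\sigma$ be a $\check G$-connection on $U$ with slope at most $n_x-1$ at each $x\in S$. Suppose that $\sigma$ has an oper structure on some dense open subset of $U$. Then there is a D-module $\mathcal F$ on $\mathrm{Bun}_D$, in a single cohomological degree, such that:*

1. *$\mathcal F$ is non-zero and holonomic;*
2. *$\mathcal F$ is $(N_D,\psi)$-equivariant and has nilpotent singular support;*
3. *$\mathcal F$ is a Hecke eigensheaf over all of $U$, with eigenvalue $\sigma$.*

Call a connection *semisimple* if it is induced from an irreducible connection for a Levi subgroup, possibly $\check G$ itself.

**Theorem B.** *Every semisimple connection has an oper structure on a dense open subset.*

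Taking $n_x=1+\lceil\text{slope at }x\rceil$, and enlarging $D$ if necessary when $g=0$, gives:

**Corollary.** *Every semisimple $\check G$-connection on a smooth affine curve is the eigenvalue of a non-zero holonomic Hecke eigensheaf. For $G=SL_n$ this holds for every connection, by the cyclic vector lemma.*

### Previous results

- **Unramified case.** Beilinson and Drinfeld [BD] treated opers. For general irreducible connections see [FaR, Appendix A] and [GR].
- **Tame case.** For reductive groups, Færgeman [Fa] constructs a coherent eigen-complex for every irreducible connection with regular singularities. He lists holonomicity and perversity as expected but does not prove them. The preprints [O] construct $\ell$-adic perverse eigensheaves in genus at least two for certain Zariski-dense parameters with tame unipotent monodromy.
- **Wild case.** Zhu [Z] attaches an eigen-complex to an oper defined on all of $U$, and notes that it is generally not holonomic. Non-zero holonomic eigensheaves were known for special families on $\mathbb P^1$: Frenkel–Gross connections [HNY, Z], hypergeometric connections [KXY], $\theta$-connections [CY], and Airy connections [JKY, Y].
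- **Oper structures.** Arinkin [A] proved Theorem B for irreducible connections and left the reducible case open.

To my knowledge, Theorem A is the first general existence theorem for holonomic eigensheaves with irregular eigenvalue. In the tame case it supplies holonomicity and perversity, with Whittaker equivariance in place of the $N$-equivariance of [Fa]. I do not claim that $\mathcal F$ is unique or irreducible, and I do not treat groups that are not simply connected.

### Method

The key idea comes from [Z]. At deep level the Hitchin Hamiltonians are too few to give a holonomic system. Zhu adds the moment map of the level group, and uses flatness to specialize the Hecke property. We do this with the moment map of $N_D$, which supplies exactly the missing number of equations. Whittaker conditions of this shape appear in [R].

The main difficulty is that an oper structure on $\sigma$ usually has apparent singularities in $U$. Following Beilinson–Drinfeld and Frenkel–Gaitsgory, we insert Weyl modules there. The result is a module over a finite, possibly non-reduced, scheme of opers. A multiplicity count (§5) shows that its Whittaker reduction is flat with non-zero fibres.

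## 2. Conventions and quoted results

Let $\ell$ be the rank of $G$. Let $P_1,\dots,P_\ell$ be basic invariants of $\mathfrak g$, of degrees $d_i$, so that $\sum d_i=\dim B$. Put $L=\omega_X(D)$.

A point of $T^*\mathrm{Bun}_D$ is a bundle $E$, trivialized over $D$, with a Higgs field $\varphi\in H^0(\mathfrak g_E\otimes L)$. The moment map of $G_D$ is $\mu=\varphi|_D$.

Fix a trivialization of $L|_D$. Residues and the Killing form then identify $\mathfrak g_D^*$ with $\mathfrak g\otimes\mathcal O_D$. Let $f$ be a sum of non-zero root vectors, one for each negative simple root, and put $\psi=f|_{\mathfrak n_D}$.

For $W\in\operatorname{Rep}\check G$, the Hecke functor $H_W:D(\mathrm{Bun}_D)\to D(\mathrm{Bun}_D\times U)$ is normalized so that $H_{\mathbf 1}\mathcal F=\mathcal F\boxtimes\mathcal O_U$. An *eigensheaf* has isomorphisms $H_W\mathcal F\simeq\mathcal F\boxtimes\sigma_W$. They are functorial in $W$ and compatible with iteration, permutation of points and restriction to diagonals [BD, §5.4]. We identify critically twisted and ordinary D-modules using the square root of the canonical bundle of $\mathrm{Bun}_G$.

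We use the following results. Let $\mathfrak Z$ be the centre of the completed enveloping algebra of $\hat{\mathfrak g}$ at the critical level.

**(Q1) The Feigin–Frenkel isomorphism** [F1; BD, §3.7]. The algebra $\mathfrak Z$ is the algebra of functions on $\check G$-opers on the punctured disc. In a coordinate $t$, such an oper is given by $\ell$ Laurent series $v_i=\sum_jv_{i,j}t^j$. For a suitable choice of the $P_i$, the element $v_{i,j}\in\mathfrak Z$ has order $d_i$, and its symbol is the $t^j$-coefficient of $P_i(\varphi)$. It has *energy* $d_i+j$, where $\mathfrak gt^{-k}$ has energy $k$.

**(Q2) Slopes** [CK, Proposition 1]. An oper has slope at most $n-1$ if and only if each $v_i$ has a pole of order at most $nd_i$.

**(Q3) Weyl modules** [FG, Lemma 1 and Theorem 1]. For each dominant weight $\lambda$ of $G$ there is a closed subscheme $\mathrm{Op}^\lambda$ of the space of opers with $v_{i,j}=0$ for $j<-d_i$. Its ideal is homogeneous for energy, and each $v_{i,-d_i}$ is constant on it. Every oper whose connection extends over the disc lies in some $\mathrm{Op}^\lambda$. The centre acts on the Weyl module $\mathbb V_\lambda=\operatorname{Ind}V_\lambda$ through $\mathcal O(\mathrm{Op}^\lambda)$.

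**(Q4) Cyclicity** [FFR, Theorem B]. Put
$$C_\lambda=\mathcal O(\mathrm{Op}^\lambda)/(v_{i,j}:j\ge0).$$
For $\zeta\in\mathfrak g$, let $\theta_\zeta$ be the character of $t^{-1}\mathfrak g[t^{-1}]$ that sends $\xi t^{-1}$ to $(\zeta,\xi)$ and kills $t^{-2}\mathfrak g[t^{-1}]$. The $\theta_\zeta$-coinvariants of $\mathbb V_\lambda$ form a $\mathfrak Z$-module $V_\lambda(\zeta)$ with underlying space $V_\lambda$. The action is that of the quantum shift of argument algebra [FFT].

If $\zeta$ is regular nilpotent, then $V_\lambda(\zeta)$ is a free $C_\lambda$-module of rank one. In particular $\dim C_\lambda=\dim V_\lambda$.

**(Q5) The Hecke property** [BD; with level structure, Z, §2.2]. Let $\Delta$ be an effective divisor for which $\mathrm{Bun}_\Delta$ is *good*, meaning $\dim T^*\mathrm{Bun}_\Delta=2\dim\mathrm{Bun}_\Delta$. Let $\mathrm{Op}_\Delta$ be the space of opers on $X\setminus\Delta$ for which the poles of $v_i$ are bounded by $d_i\Delta$. It is a torsor under $\bigoplus_iH^0(\omega_X(\Delta)^{d_i})$. Let $\mathcal E$ be the universal oper.

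The critically twisted module of differential operators $\mathcal D_\Delta$ is the localization of the vacuum modules of level $\Delta$. The algebra $\mathcal O(\mathrm{Op}_\Delta)$ acts on it, compatibly with the local centres, and the symbols are the Hitchin Hamiltonians. This action commutes with the action of $\mathfrak g_\Delta$ by right multiplication. Over $X\setminus\Delta$ there are canonical isomorphisms
$$H_W(\mathcal D_\Delta)\simeq\mathcal D_\Delta\boxtimes_{\mathcal O(\mathrm{Op}_\Delta)}\mathcal E_W ,$$
satisfying the eigensheaf compatibilities and commuting with both actions. (Zhu states compatibility with any commutative algebra of endomorphisms of the vacuum modules. Apply this to each element of $\mathfrak g_\Delta$.)

## 3. The nilpotent cone

Put
$$r=\dim\mathfrak n_D,\qquad a=\sum_i h^0(L^{d_i}),\qquad \nu=\dim\mathrm{Bun}_G+r=\dim N\cdot\deg L+\ell(g-1).$$
Since $H^1(L^{d_i})=0$, Riemann–Roch gives $a=\dim B\cdot\deg L+\ell(1-g)$. Hence
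$$a+r=\dim\mathrm{Bun}_D. \tag{1}$$

**Lemma 1.** *The stack of pairs $(E,\varphi)$, with $E\in\mathrm{Bun}_G$ and $\varphi\in H^0(\mathfrak g_E\otimes L)$ nilpotent, has dimension at most $\nu$. For every $z\in X$, the locus where $\varphi(z)$ is not regular has dimension less than $\nu$.*

*Proof.* For a nilpotent $\varphi$ there is a $B$-reduction of $E$ with $\varphi\in H^0(\mathfrak n_E\otimes L)$. Indeed, choose one at the generic point and extend it by properness. Let $\varphi_\alpha\in H^0(L_\alpha\otimes L)$ be the simple root components. Then $\varphi(z)$ is regular exactly when all $\varphi_\alpha(z)$ are non-zero.

We treat two cases. In each, countably many finite type stacks map representably onto the locus in question, so it suffices to bound their dimensions.

*Case 1: some $\varphi_\alpha$ vanishes identically.* We use Ginzburg's argument [G1]. Let $P$ be the minimal parabolic attached to $\alpha$, with nilradical $\mathfrak u$. Then $\varphi\in H^0(\mathfrak u_E\otimes L)$. Consider the morphism of smooth stacks
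$$\pi:\mathrm{Bun}_P\to\mathcal Y=\mathrm{Bun}_D/P(\mathcal O_D).$$
Its differential is induced by the inclusion $\mathfrak p_E\subset\mathfrak p_E+\mathfrak g_E(-D)$, whose quotient is $(\mathfrak g/\mathfrak p)_E(-D)$. By Serre duality, the kernel of the codifferential is $H^0(\mathfrak u_E\otimes L)$.

The union of the kernels of a codifferential is isotropic in $T^*\mathcal Y$. Its dimension is therefore at most $\dim\mathcal Y=\nu-\deg D<\nu$.

*Case 2: no $\varphi_\alpha$ vanishes identically.* Deformations of the $B$-bundle together with $\varphi$ are governed by
$$\mathcal K=[\mathfrak b_E\xrightarrow{\operatorname{ad}\varphi}\mathfrak n_E\otimes L].$$
The cokernel is torsion, so $\mathbb H^2(\mathcal K)=0$. The stack of such pairs is thus smooth of dimension $-\chi(\mathcal K)=\nu$.

The divisor of $\varphi_\alpha$ defines a map to a symmetric power of $X$. Its differential is the composite of surjections
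$$\mathbb H^1(\mathcal K)\to H^0(\operatorname{coker}\operatorname{ad}\varphi)\to H^0\big(\operatorname{coker}(\varphi_\alpha:\mathcal O\to L_\alpha\otimes L)\big).$$
So the map is smooth, and the condition $\varphi_\alpha(z)=0$ has codimension at least one. ∎

A *chart* will mean $T=T_0\times_{\mathrm{Bun}_G}\mathrm{Bun}_D$, where $T_0$ is connected, affine and smooth over $\mathrm{Bun}_G$. Charts are smooth affine $G_D$-varieties, and they cover $\mathrm{Bun}_D$.

Put $e=\dim T-\dim\mathrm{Bun}_D$. The pullback $\mathrm{Higgs}_T\subset T^*T$ of $T^*\mathrm{Bun}_D$ is locally defined by $e$ equations. The $a$ Hitchin Hamiltonians cut out the nilpotent cone $\mathrm{Nilp}_T$ inside it.

By (1), these are $\dim T-r$ equations in all. By Lemma 1, $\dim\mathrm{Nilp}_T\le\dim T+r$. So the equations form a regular sequence along $\mathrm{Nilp}_T$. They are homogeneous, and $\mathrm{Nilp}_T$ contains the zero section. This gives:

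**Corollary 2.** *The scheme $\mathrm{Higgs}_T$ is a local complete intersection of codimension $e$, so $\mathrm{Bun}_D$ is good. The Hitchin Hamiltonians form a regular sequence on it. The scheme $\mathrm{Nilp}_T$ has pure dimension $\dim T+r$. For each $z\in X$, the condition that $\varphi(z)$ be regular defines a dense open subset of $\mathrm{Nilp}_T$.*

For a coherent $\mathcal D_T$-module $Q$ with $\operatorname{SS}Q\subset\mathrm{Nilp}_T$, let $c(Q)$ be the sum of the multiplicities of $\operatorname{gr}Q$ along the components of $\mathrm{Nilp}_T$. It is independent of the good filtration and additive in exact sequences. Let $c_0>0$ be the same sum for $\mathcal O_{\mathrm{Nilp}_T}$.

## 4. Whittaker reduction

Write $\mathcal U=\mathcal U(\mathfrak g_D)$. An *equivariant $\mathcal U$-module* is a $\mathcal U$-module $K$ with a rational $G_D$-action for which $\mathcal U\otimes K\to K$ is equivariant. Put
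$$\operatorname{Wh}_i(K)=\operatorname{Tor}_i^{\mathcal U(\mathfrak n_D)}(\mathbb C_\psi,K),\qquad \operatorname{Wh}=\operatorname{Wh}_0 .$$

The next lemma extends the exactness of Kostant's Whittaker functor to truncated currents. The proof is the Kazhdan grading argument; compare [G2]. It applies equally to $-\psi$.

**Lemma 3.** *For every equivariant $K$ we have $\operatorname{Wh}_i(K)=0$ for $i>0$.*

*Suppose that $K=\mathcal UK_0$, with $K_0$ finite dimensional and $G_D$-stable, and filter $K$ by the subspaces $\mathcal U_{\le k}K_0$. If $\operatorname{supp}\operatorname{gr}K\subset\mathfrak g\otimes\mathcal O_D$ contains an element that is regular at every $x\in S$, then $\operatorname{Wh}(K)\ne0$.*

*Proof.* Every equivariant module is a union of submodules of the form $\mathcal UK_0$. So assume $K$ has this form.

Let $\Sigma=f+\mathfrak b\otimes\mathcal O_D$ be the space of functionals restricting to $\psi$. By Kostant's theorem, $G\times(f+\mathfrak b)\to\mathfrak g^{\rm reg}$ is smooth and surjective. Hence $G_D\times\Sigma\to\mathfrak g\otimes\mathcal O_D$ is smooth, and its image consists of the elements regular at every $x\in S$. Since $\operatorname{gr}K$ is equivariant, flatness of this map gives
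$$\operatorname{Tor}_i^{\operatorname{Sym}\mathfrak g_D}(\mathcal O(\Sigma),\operatorname{gr}K)=0\qquad(i>0). \tag{2}$$
Under the hypothesis on the support, $\operatorname{Tor}_0$ is non-zero.

Form the Rees algebra $\mathcal U_\hbar$ and the Rees module $K_\hbar$. An element of Rees degree $k$ and $\check\rho$-weight $j$ is given degree $k-j\in\frac12\mathbb Z$. Thus $\hbar$ has degree one. For a weight vector $\xi\in\mathfrak n_D$, placed in Rees degree one, the element $\xi-\psi(\xi)$ is homogeneous. So the right module
$$J_\hbar=\mathcal U_\hbar\Big/\sum_{\xi\in\mathfrak n_D}(\xi-\psi(\xi))\,\mathcal U_\hbar$$
is graded. By PBW it is free over $\mathbb C[\hbar]$ on monomials in $\mathfrak b^-\otimes\mathcal O_D$. Its degrees are therefore non-negative, and $J_\hbar/\hbar=\mathcal O(\Sigma)$.

Resolve $K_\hbar$ by finitely generated graded free $\mathcal U_\hbar$-modules and tensor with $J_\hbar$. This gives a complex $C$ of $\mathbb C[\hbar]$-free graded modules, each with degrees bounded below. The complex $C/\hbar$ computes the Tor groups in (2), and $C/(\hbar-1)$ computes $\operatorname{Wh}_*(K)$.

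By (2), $\hbar$ is surjective on $H_i(C)$ for $i>0$. As degrees are bounded below, these groups vanish. Also $\hbar$ is injective on $H_0(C)$, so $H_0(C)$ is free over $\mathbb C[\hbar]$. It is non-zero if $H_0(C/\hbar)$ is. Now put $\hbar=1$. ∎

Let $Q$ be a weakly $G_D$-equivariant D-module on a chart $T$. We identify $Q$ with its global sections. For $\xi\in\mathfrak g_D$, let $\xi*q$ be the derivative of the group action on $q$, minus the action of the vector field $\xi_T$.

This is an action of $\mathfrak g_D$ by $\mathcal D_T$-linear endomorphisms, and it makes $Q$ an equivariant $\mathcal U$-module. On differential operators it is right multiplication by $-\xi_T$. The quotient $\operatorname{Wh}(Q)$ is an $(N_D,\psi)$-equivariant D-module. The construction commutes with change of chart, so it is defined on $\mathrm{Bun}_D$.

**Proposition 4.** *The functor $\operatorname{Wh}$ is exact on weakly equivariant D-modules. If $Q$ is coherent and $\operatorname{SS}Q\subset\mathrm{Nilp}_T$, then $\operatorname{Wh}(Q)$ is holonomic, and*
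$$\operatorname{Wh}(Q)\ne0\iff c(Q)>0 .$$

*Proof.* Exactness is Lemma 3. For a non-zero coherent module, $\operatorname{codim}\operatorname{SS}Q$ is the least $j$ with $\operatorname{Ext}^j_{\mathcal D_T}(Q,\mathcal D_T)\neq0$ [HTT, Theorem 2.6.7].

Each of these Ext groups is an equivariant $\mathcal U$-module. The Lie algebra acts contragrediently, by functoriality. The group action is rational because $Q$ has an equivariant resolution by modules $\mathcal D_T\otimes K_0$ with $K_0$ finite dimensional.

By Lemma 3, the Chevalley complex $\Lambda^\bullet\mathfrak n_D\otimes Q$ resolves $\operatorname{Wh}(Q)$. Dualizing gives a spectral sequence
$$H^p\big(\mathfrak n_D,\operatorname{Ext}^j(Q,\mathcal D_T)\otimes\mathbb C_\psi\big)\Rightarrow\operatorname{Ext}^{p+j}(\operatorname{Wh}Q,\mathcal D_T).$$
By Poincaré duality for the nilpotent algebra $\mathfrak n_D$, and Lemma 3 for $-\psi$, only $p=r$ contributes. So if $\operatorname{Wh}Q\neq0$, then
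$$\dim\operatorname{SS}(\operatorname{Wh}Q)\le\dim\operatorname{SS}Q-r.$$
By Corollary 2 the right side is at most $\dim T$, which proves holonomicity. If $c(Q)=0$, the right side is less than $\dim T$, and Bernstein's inequality forces $\operatorname{Wh}Q=0$.

Now suppose $c(Q)>0$. Choose a finite dimensional $G_D$-stable generating subspace $K_0\subset Q$, and put $K=\mathcal U*K_0$. For $q\in K_0$,
$$\xi_1*\cdots*\xi_k*q\equiv(-1)^k\,\xi_{1,T}\cdots\xi_{k,T}\,q\pmod{\mathcal D_{\le k-1}K_0}.$$
We obtain a map $\operatorname{gr}K\to\operatorname{gr}Q$, semilinear over $(-\mu)^*$, whose image generates $\operatorname{gr}Q$. Supports are conic, so $\mu(\operatorname{SS}Q)\subset\operatorname{supp}\operatorname{gr}K$.

The set $\operatorname{SS}Q$ contains a component of $\mathrm{Nilp}_T$. By Corollary 2, it contains a Higgs field that is regular at every $x\in S$. Lemma 3 gives $0\ne\operatorname{Wh}K\subset\operatorname{Wh}Q$. ∎

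## 5. Apparent singularities

Let $\sigma$ be as in Theorem A. Choose a finite set $Y\subset U$ and an oper $\chi$ on $U'=U\setminus Y$ with underlying connection $\sigma|_{U'}$. By (Q3), the restriction of $\chi$ at each $y\in Y$ lies in some $\mathrm{Op}^{\lambda_y}$. Put
$$D'=D+Y,\qquad A=\mathcal O(\mathrm{Op}_{D'}),\qquad V=\bigotimes_{y\in Y}V_{\lambda_y}.$$
By (Q2), $\chi\in\mathrm{Op}_{D'}$. Corollary 2 holds for $D'$ as well, so (Q5) applies to $D'$.

### Coordinates

Fix a local coordinate at each $y\in Y$, and write $v^y_{i,j}\in A$ for the local coefficients.

Taking $\chi$ as origin, identify $\mathrm{Op}_{D'}$ with $\bigoplus_iH^0(L(Y)^{d_i})$. Choose linear functions $h_1,\dots,h_a$, each depending on one summand, that restrict to coordinates on $\bigoplus_iH^0(L^{d_i})$.

Since $H^1(L^{d_i})=0$, the $h_k$ and the polar coefficients $v^y_{i,j}$ with $-d_i\le j<0$ are affine coordinates on $\mathrm{Op}_{D'}$. Each $v^y_{i,j}$ with $j\ge0$ is an affine combination of the $h_k$ and of polar coefficients *with the same index $i$*.

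### The modules $\mathcal M$ and $\mathcal P$

Let $\mathbb M$ be the tensor product of the vacuum modules of level $n_x$ at $x\in S$ and the Weyl modules $\mathbb V_{\lambda_y}$ at $y\in Y$. Let $\mathcal M$ be its localization on $\mathrm{Bun}_D$.

The module $\mathbb V_\lambda$ is the tensor product over $\mathcal U(\mathfrak g)$ of $\operatorname{Ind}_{t\mathfrak g[[t]]}^{\hat{\mathfrak g}}\mathbb C$ with $V_\lambda$. So the pullback of $\mathcal M$ to $\mathrm{Bun}_{D'}$ is the zeroth homology of the Chevalley complex
$$\Lambda^\bullet\mathfrak g_Y\otimes\mathcal D_{D'}\otimes V. \tag{3}$$
The associated graded of (3) is the Koszul complex of the moment map of $G_Y$, tensored with $V$. By Corollary 2 for $D$ and for $D'$, the components of this moment map form a regular sequence.

Thus (3) is a resolution. Moreover, for the order filtration, $\operatorname{gr}\mathcal M$ is locally free of rank $\dim V$ on $\mathrm{Higgs}_T$. The action of $A$ descends to $\mathcal M$, since $G_Y$ is connected.

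The symbols of the $h_k$ act on $\operatorname{gr}\mathcal M$ as the Hitchin Hamiltonians for $L$. By Corollary 2, the Koszul complex of the $h_k$ on $\mathcal M$ resolves
$$\mathcal P=\mathcal M/(h_1,\dots,h_a)\mathcal M,$$
and $\operatorname{gr}\mathcal P$ is locally free of rank $\dim V$ on $\mathrm{Nilp}_T$. So on every chart
$$c(\mathcal P)=\dim V\cdot c_0. \tag{4}$$

Let $R$ be the quotient of $A$ by the $h_k$ and by the equations of all the $\mathrm{Op}^{\lambda_y}$. By (Q3), $R$ acts on $\mathcal P$. The oper $\chi$ defines a maximal ideal $\mathfrak m_\chi\subset R$.

The action of $A$ commutes with differential operators and with the $*$-action, hence with the connected group $G_D$. So $\mathcal P$ is weakly equivariant, and $R$ acts equivariantly.

### The multiplicity count

The next lemma uses a leading term argument as in [FFR].

**Lemma 5.** $\dim R\le\dim V$.

*Proof.* The algebra $R$ is generated by the $v^y_{i,j}$ with $-d_i<j<0$. Filter it by giving this generator weight $d_i+j$, which lies between $1$ and $d_i-1$. For $j\ge0$, the element $v^y_{i,j}$ has filtration degree at most $d_i-1$ in $R$. This is less than its energy.

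Take an equation of $\mathrm{Op}^{\lambda_y}$ that is homogeneous of energy $w$. Each of its monomials involving some $j\ge0$ has filtration degree less than $w$. Deleting those monomials therefore gives a relation in $\operatorname{gr}R$.

Hence $\operatorname{gr}R$ is a quotient of $\bigotimes_yC_{\lambda_y}$, which has dimension $\dim V$ by (Q4). ∎

**Lemma 6.** *For each maximal ideal $\mathfrak m\subset R$, we have $c(\mathcal P/\mathfrak m\mathcal P)\le c_0$.*

*Proof.* Let $-d_i<j<0$ and $w=d_i+j$. The subspace $v_{i,j}V_\lambda\subset\mathbb V_\lambda$ has energy $w$. A PBW monomial of energy $w$ has length at most $w$, with equality exactly when all its factors lie in $\mathfrak gt^{-1}$. Every shorter one is killed by $\theta_\zeta$.

So $v_{i,j}$ raises the PBW filtration of $\mathbb V_\lambda$ by at most $w$. Its degree $w$ symbol is an endomorphism of
$$\operatorname{gr}\mathbb V_\lambda=\mathcal O(\mathfrak g[[t]]dt)\otimes V_\lambda .$$
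On the fibre at $\varphi$, this symbol acts as $v_{i,j}$ does on $V_\lambda(\varphi(0))$.

Étale locally on $T$, trivialize the universal bundle on the formal discs at $S\cup Y$. By the definition of localization, $\mathcal M$ is then a filtered quotient of $\mathcal O_T\otimes\mathbb M$, compatibly with the local centres. The fibre of $\operatorname{gr}\mathcal M$ at a Higgs field is the fibre of $\operatorname{gr}\mathbb M$ at its expansions. Consequently, the symbols of the $v^y_{i,j}$ act on the fibre of $\operatorname{gr}\mathcal P$ at $(E,\varphi)$ as they do on $\bigotimes_yV_{\lambda_y}(\varphi(y))$.

These symbols have positive degree, and each $v^y_{i,j}$ acts on $\mathcal P/\mathfrak m\mathcal P$ by a scalar. So $\operatorname{gr}(\mathcal P/\mathfrak m\mathcal P)$ is a quotient of their joint cokernel on $\operatorname{gr}\mathcal P$.

By (Q4), that cokernel has one-dimensional fibres wherever all $\varphi(y)$ are regular. By Corollary 2, this locus is dense in $\mathrm{Nilp}_T$. By Nakayama's lemma, the cokernel is locally a quotient of $\mathcal O_{\mathrm{Nilp}_T}$ there. ∎

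**Proposition 7.** *The holonomic module $\operatorname{Wh}(\mathcal P)$ is flat over $R$. Its fibre at every maximal ideal of $R$ is non-zero.*

*Proof.* Work on any chart. The algebra $R$ is the product of its Artinian localizations $R_{\mathfrak m}$. For $k\ge0$ there are surjections
$$\beta_{\mathfrak m,k}:(\mathfrak m^k/\mathfrak m^{k+1})\otimes\mathcal P/\mathfrak m\mathcal P\longrightarrow\mathfrak m^k\mathcal P/\mathfrak m^{k+1}\mathcal P .$$
Together with (4) and Lemmas 6 and 5, they give
$$\dim V\cdot c_0=c(\mathcal P)\le\sum_{\mathfrak m}\dim R_{\mathfrak m}\cdot c(\mathcal P/\mathfrak m\mathcal P)\le\dim R\cdot c_0\le\dim V\cdot c_0 .$$
All of these inequalities are therefore equalities. It follows that
$$c(\mathcal P/\mathfrak m\mathcal P)=c_0>0,\qquad c(\ker\beta_{\mathfrak m,k})=0 .$$

Apply Proposition 4. The first equality shows that $\operatorname{Wh}(\mathcal P)/\mathfrak m\operatorname{Wh}(\mathcal P)=\operatorname{Wh}(\mathcal P/\mathfrak m\mathcal P)$ is non-zero.

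The second shows that each $\operatorname{Wh}(\beta_{\mathfrak m,k})$ is an isomorphism. By exactness, these are the corresponding multiplication maps for $\operatorname{Wh}(\mathcal P)$. Flatness follows from the local criterion for a nilpotent ideal, which needs no finiteness hypothesis [M, Theorem 22.3]. ∎

Define
$$\boxed{\ \mathcal F=\operatorname{Wh}(\mathcal P)\otimes_RR/\mathfrak m_\chi .\ }$$
It is non-zero, holonomic and $(N_D,\psi)$-equivariant. As a quotient of $\mathcal P$, it has nilpotent singular support. This proves parts 1 and 2 of Theorem A.

## 6. The Hecke property

### Over $U'$

Call a D-module $Q$ with an $A$-action an *eigenmodule* if it carries $A$-linear isomorphisms $H_WQ\simeq Q\boxtimes_A\mathcal E_W$ over $U'$, satisfying the eigensheaf compatibilities.

**Lemma 8.** *Let $\cdots\to Q_1\to Q_0$ be a complex of eigenmodules whose differentials respect this structure. If it is a resolution of $Q$, then $Q$ is an eigenmodule.*

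*Proof.* The functor $H_W$ has finite cohomological amplitude, and each $H_WQ_k$ lies in degree zero. So $H_WQ$ is computed by $Q_\bullet\boxtimes_A\mathcal E_W$. Since $\mathcal E_W$ is flat over $A$, this complex resolves $Q\boxtimes_A\mathcal E_W$. The compatibilities are equalities of morphisms of D-modules, and they pass from $Q_0$ to its quotient. ∎

By (Q5), $\mathcal D_{D'}$ is an eigenmodule, and the actions of $A$ and $\mathfrak g_{D'}$ respect this structure. Apply Lemma 8 to four resolutions in turn.

1. The complex (3) shows that the pullback of $\mathcal M$ to $\mathrm{Bun}_{D'}$ is an eigenmodule. This pullback is exact, is fully faithful on D-modules, and commutes with Hecke functors over $U'$. So $\mathcal M$ is an eigenmodule.
2. The Koszul complex of $h_1,\dots,h_a$ shows that $\mathcal P$ is an eigenmodule.
3. The Chevalley complex for $(\mathfrak n_D,\psi)$ is a resolution by Lemma 3. So $\operatorname{Wh}(\mathcal P)$ is an eigenmodule.
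4. Tensor $\operatorname{Wh}(\mathcal P)$ with a free $R$-resolution of $R/\mathfrak m_\chi$. By Proposition 7, this resolves $\mathcal F$. So $\mathcal F$ is an eigenmodule.

Since $A$ acts on $\mathcal F$ through $\chi$, we obtain compatible isomorphisms
$$H_W\mathcal F|_{\mathrm{Bun}_D\times U'}\simeq\mathcal F\boxtimes\sigma_W|_{U'}. \tag{5}$$

### Across $Y$

The next lemma is the D-module form of an argument of Nadler and Yun [NY].

**Lemma 9.** *Every covector in the singular support of a cohomology module of $H_W\mathcal F$ has zero component along $U$.*

*Proof.* Assume $W$ is irreducible, and work locally on $U$ with an étale coordinate. Choose a $G[[t]]$-equivariant resolution $Z$ of the Schubert variety of $W$. Let $\widetilde{\mathcal H}$ be the associated resolution of the stack of Hecke modifications $(E,E',u)$.

The map $p$ from $\widetilde{\mathcal H}$ to $E\in\mathrm{Bun}_D$ is smooth. The map $q$ to $(E',u)\in\mathrm{Bun}_D\times U$ is proper. By the equivariant decomposition theorem for $Z$, the complex $H_W\mathcal F$ is a summand of a shift of $q_*p^*\mathcal F$.

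Let $(\varphi',\tau)$ be a covector in its singular support. By the estimate for proper direct images [K, Theorem 4.27], at some point of $\widetilde{\mathcal H}$ we have
$$q^*(\varphi',\tau)=p^*\varphi\qquad\text{with }\varphi\in\operatorname{SS}\mathcal F .$$
We evaluate this identity on two kinds of tangent vectors.

First, reglue $E$ and $E'$ simultaneously at a point $z\in U\setminus\{u\}$, by an arbitrary infinitesimal loop $\xi$. This gives $\operatorname{Res}_z(\varphi-\varphi',\xi)=0$. So $\varphi=\varphi'$ away from $u$, and $\varphi'$ is nilpotent.

Second, centre the coordinate $t$ at $u$. Trivialize the bundles on the disc so that the modification is $t^\varpi$ for a coweight $\varpi$. Replace $t$ by $t-\varepsilon$, keeping fixed $E$, its trivialization and the point of $Z$. This tangent vector is killed by $dp$. It moves $u$ with unit speed and changes the gluing of $E'$ by $\pm\varpi/t$. Hence
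$$\tau=\pm(\varphi'(u),\varpi).$$

Neither $\varphi'$ nor $\varphi=\operatorname{Ad}(t^{\pm\varpi})\varphi'$ has a pole at $u$. So $\varphi'(u)$ lies in a parabolic subalgebra whose Levi factor is the centralizer of $\varpi$. Its Levi component is nilpotent, hence orthogonal to the central element $\varpi$. Thus $\tau=0$. ∎

By Kashiwara's equivalence, a non-zero coherent module supported on $\mathrm{Bun}_D\times Y$ has singular covectors with $\tau\ne0$. So the cohomology modules of $H_W\mathcal F$ have no non-zero subquotients supported there.

With (5), this shows that $H_W\mathcal F$ lies in degree zero and is the intermediate extension of its restriction over $U'$. The same is true of $\mathcal F\boxtimes\sigma_W$. So (5) extends uniquely over $U$.

Each compatibility is an equality of morphisms between modules of the form $\mathcal F\boxtimes(\text{a connection on }U^k)$. It holds over $(U')^k$, hence over $U^k$. This completes the proof of Theorem A. ∎

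## 7. Proof of Theorem B

Work over the field $\mathbb C(X)$, with a non-zero derivation $\partial$. Bundles for connected reductive groups are trivial over this field. For a standard Levi subalgebra $\mathfrak l\subset\check{\mathfrak g}$, an *oper form* is a connection
$$\nabla=\partial+\sum_\beta c_\beta f_\beta+b .$$
Here $\beta$ runs over the simple roots of $\mathfrak l$, the $f_\beta$ are negative root vectors, $c_\beta\in\mathbb C(X)^\times$, and $b$ takes values in the standard Borel subalgebra of $\mathfrak l$.

An irreducible connection for a reductive group is gauge equivalent to an oper form [A, §1.2]. So a semisimple connection has an oper form for some standard Levi $\mathfrak l$. By induction on the number of missing simple roots, it suffices to prove the following.

**Claim.** *If $\alpha$ is a simple root outside $\mathfrak l$, then $\nabla+sf_\alpha$ is gauge equivalent to $\nabla$ for some $s\in\mathbb C(X)^\times$.*

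Let $\mathfrak l'$ be the Levi subalgebra obtained by adding $\alpha$. For $k\geq1$, let $\mathfrak u_k\subset\mathfrak l'$ be the sum of the root spaces in which $\alpha$ has coefficient $-k$. Then $\bigoplus_k\mathfrak u_k$ is a graded nilpotent algebra normalized by $\mathfrak l$, and $f_\alpha\in\mathfrak u_1$.

Choose an affine open $\operatorname{Spec}O\subset X$ on which $\nabla$ has no poles and $\partial$ generates the tangent bundle. Algebraic de Rham cohomology is finite dimensional, so we can write
$$\mathfrak u_k\otimes O=\nabla(\mathfrak u_k\otimes O)\oplus I_k,\qquad\dim I_k<\infty .$$
Choose linear endomorphisms $\gamma_k$ of $\mathfrak u_k\otimes O$ such that $w-\nabla\gamma_k(w)\in I_k$ for all $w$.

Start from $\nabla+sf_\alpha$ with $s\in O$. For $k=1,2,\dots$ in turn, apply the gauge transformation $\exp\gamma_k(w_k)$, where $w_k$ is the current component in $\mathfrak u_k\otimes O$. This replaces $w_k$ by an element of $I_k$ and leaves the lower components unchanged. At every stage, the component in degree $j$ is a homogeneous polynomial of degree $j$ in $s$.

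We end with $\nabla+\sum_k\eta_k(s)$, where $\eta_k:O\to I_k$ is a homogeneous polynomial map of degree $k$. Restrict $s$ to a finite dimensional subspace of $O$ of dimension greater than $\sum_k\dim I_k$. There are then fewer homogeneous equations $\eta_k(s)=0$ than unknowns, so they have a common non-zero solution. This proves the claim and Theorem B. ∎

## References

- [A] D. Arinkin, *Irreducible connections admit generic oper structures*, arXiv:1602.08989.
- [BD] A. Beilinson, V. Drinfeld, *Quantization of Hitchin's integrable system and Hecke eigensheaves*, manuscript.
- [CK] T.-H. Chen, M. Kamgarpour, *Preservation of depth in local geometric Langlands correspondence*, arXiv:1404.0598.
- [CY] T.-H. Chen, L. Yi, *Geometric Langlands for irregular theta connections and epipelagic representations*, arXiv:2407.20593.
- [Fa] J. Færgeman, *Motivic realization of rigid G-local systems on curves and tamely ramified geometric Langlands*, arXiv:2405.18268.
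- [FaR] J. Færgeman, S. Raskin, *Non-vanishing of geometric Whittaker coefficients for reductive groups*, arXiv:2207.02955.
- [FFR] B. Feigin, E. Frenkel, L. Rybnikov, *Opers with irregular singularity and spectra of the shift of argument subalgebra*, arXiv:0712.1183.
- [FFT] B. Feigin, E. Frenkel, V. Toledano Laredo, *Gaudin models with irregular singularities*, Adv. Math. 223 (2010).
- [F1] E. Frenkel, *Langlands correspondence for loop groups*, Cambridge, 2007.
- [F2] E. Frenkel, *Ramifications of the geometric Langlands program*, arXiv:math/0611294.
- [FG] E. Frenkel, D. Gaitsgory, *Weyl modules and opers without monodromy*, arXiv:0706.3725.
- [GR] D. Gaitsgory, S. Raskin, *Proof of the geometric Langlands conjecture I*, arXiv:2405.03599, and its sequels.
- [G1] V. Ginzburg, *The global nilpotent variety is Lagrangian*, Duke Math. J. 109 (2001).
- [G2] V. Ginzburg, *Harish-Chandra bimodules for quantized Slodowy slices*, Represent. Theory 13 (2009).
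- [HNY] J. Heinloth, B. C. Ngô, Z. Yun, *Kloosterman sheaves for reductive groups*, Ann. of Math. 177 (2013).
- [HTT] R. Hotta, K. Takeuchi, T. Tanisaki, *D-modules, perverse sheaves, and representation theory*, Birkhäuser, 2008.
- [JKY] K. Jakob, M. Kamgarpour, L. Yi, *Airy sheaves for reductive groups*, arXiv:2111.02256.
- [KXY] M. Kamgarpour, D. Xu, L. Yi, *Hypergeometric sheaves for classical groups via geometric Langlands*, arXiv:2201.08063.
- [K] M. Kashiwara, *D-modules and microlocal calculus*, AMS, 2003.
- [M] H. Matsumura, *Commutative ring theory*, Cambridge, 1986.
- [NY] D. Nadler, Z. Yun, *Spectral action in Betti geometric Langlands*, Israel J. Math. 232 (2019).
- [O] OpenAI, *Constructible tame Hecke eigensheaves in positive characteristic* and *Tame Hecke eigensheaves with several marked points*, preprints, 2026, github.com/openai/math.
- [R] S. Raskin, *W-algebras and Whittaker categories*, Selecta Math. 27 (2021).
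- [Y] L. Yi, *An explicit local geometric Langlands for supercuspidal representations: the toral case*, arXiv:2506.13179.
- [Z] X. Zhu, *Frenkel-Gross' irregular connection and Heinloth-Ngô-Yun's are the same*, arXiv:1603.05796.
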